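# The price of nonparametric empirical Bayes in the sparse normal means model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nonparametric maximum likelihood estimator of the mixing distribution in the normal means model, when almost all means are close to zero. We settle two questions left open by the work of Jiang and Zhang. First, under the global null hypothesis, twice the nonparametric log likelihood ratio is asymptotic to $\gamma\sqrt{2\log n}$, for a constant $\gamma$ defined through a stationary Gaussian process. Second, the maximal risk of the resulting empirical Bayes estimator over any shrinking $\ell_p$-ball equals, to first order, the minimax risk plus $(\gamma/12)(2\log n)^{3/2}$. The estimator is therefore asymptotically minimax if and only if the minimax risk is of larger order than $(\log n)^{3/2}$. For nearly black vectors the transition occurs at $\sqrt{\log n}$ signals.

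## 1 Introduction

The nonparametric maximum likelihood estimator (NPMLE) of a prior gives an empirical Bayes method without tuning parameters, and it is widely used and studied [6, 8, 12, 13, 20]. Its theory stops short of the sparsest problems, because the available bounds carry large powers of $\log n$. In this paper we determine how much the NPMLE overfits in these problems, and what this costs in testing and in estimation.

We observe
$$Y_i=\theta_i+\varepsilon_i,\qquad i=1,\ldots,n,$$
where the $\varepsilon_i$ are independent standard normal and $\theta\in\mathbb R^n$ is fixed. For a probability measure $G$ on $\mathbb R$ let $f_G(y)=\int\varphi(y-u)\,dG(u)$. The NPMLE $\hat G$ maximises $\prod_i f_G(Y_i)$ over all $G$. It yields the log likelihood ratio and the general maximum likelihood empirical Bayes (GMLEB) estimator
$$\Lambda_n=\sum_{i=1}^n\log\frac{f_{\hat G}(Y_i)}{\varphi(Y_i)},\qquad \hat\theta_i=\frac{\int u\,\varphi(Y_i-u)\,d\hat G(u)}{f_{\hat G}(Y_i)}.$$

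Hartigan [7] observed that the likelihood ratio for testing $\theta=0$ diverges already against two-component mixtures. For that alternative the rate is $\log\log n$ [2, 18]. For arbitrary mixtures with support in a fixed bounded set there is a limit distribution [1, 5]. For the unrestricted statistic, Jiang and Zhang proved an upper bound of order $(\log n)^2$ in [9]. In [10] they obtained a lower bound of order $\sqrt{\log n}$, and an upper bound of order $\log n$ under a restriction on the support. To our knowledge the true rate has remained unknown.

The same authors showed in [8] that the GMLEB estimator is asymptotically minimax over $\ell_p$-balls that are not too small. Their condition requires the minimax risk to exceed at least $(\log n)^5$, and $(\log n)^{5+3/p}$ if $p<2$. Smaller balls were left open. They cannot all be reached by improving the general regret bound, since the minimax regret over bounded means is at least of order $(\log n/\log\log n)^2$ [19]. This exceeds the threshold $(\log n)^{3/2}$ that we find.

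We close both gaps, including the constants. Our starting point is the analysis of the marginal maximum likelihood estimator for the horseshoe prior by van der Pas, Szabó and van der Vaart [22, 23], which has a precursor in [11]. They split the derivative of the marginal log likelihood according to the sizes of the coordinates. A detectable coordinate contributes at most a constant, however large it is, while the coordinates near zero produce a negative drift. This ties the estimated hyperparameter to the number of detectable signals.

We apply this split to the directional derivatives of the likelihood in the whole mixing distribution. The drift must then be controlled in infinitely many directions. Positivity of the mixing distribution reduces these to effectively $\sqrt{\log n}$ directions, and in almost all of them the likelihood equations become those of a Gaussian least squares problem.

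Section 2 treats the likelihood ratio and Section 3 the risk. The longer proofs are in the appendices.

### 1.1 Notation

The standard normal density and upper tail probability are $\varphi$ and $\bar\Phi$. We write $\|\cdot\|_2$ for the Euclidean norm, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\varphi)$. We abbreviate
$$a=\sqrt{2\log n},\qquad \rho(\theta)=\sum_{i=1}^n\min(\theta_i^2,a^2).$$

## 2 The likelihood ratio

### 2.1 Definitions

Let $Z$ be the centred stationary Gaussian process with covariance $e^{-(u-u')^2/2}$. For a compact interval $J$ put
$$\Gamma(J)=\sup_\mu\Big\{2\int Z\,d\mu-\iint e^{-(u-u')^2/2}\,d\mu(u)\,d\mu(u')\Big\},$$
where $\mu$ ranges over the finite nonnegative measures on $J$.

**Lemma 2.1.** *There is a constant $\gamma\in[1/\sqrt{8\pi},\infty)$ such that $\Gamma([0,T])/T\to\gamma$ almost surely and in mean, as $T\to\infty$.*

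*Proof.* The kernel is positive, so dropping cross terms shows that $\Gamma$ is subadditive over adjacent intervals. It is also nonnegative and increasing in $J$, and $\Gamma([0,1])\le e^{1/2}\sup_{[0,1]}Z^2$ is integrable. As $Z$ is ergodic, Kingman's subadditive ergodic theorem gives the limit. The choice $d\mu=Z_+\,du/\sqrt{2\pi}$ and Young's inequality give $\Gamma([0,T])\ge\int_0^TZ_+^2\,du/\sqrt{2\pi}$, which has mean $T/\sqrt{8\pi}$. ∎

We do not know a closed form for $\gamma$.

### 2.2 Rate of divergence

**Theorem 2.2.** *If $\theta=0$, then $2\Lambda_n/\sqrt{2\log n}\to\gamma$ in probability.*

*Proof.* See Section C.1. ∎

The following picture guides the proof. An atom of $\hat G$ at $u$ perturbs the standardised density mainly near $2u$. The observations extend to $\pm a$, so atoms in $[-a/2,a/2]$ are able to fit noise, as in the two-component problem [2, 18]. Each unit of length of this interval contributes $\gamma$ to $2\Lambda_n$.

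## 3 Risk

### 3.1 Sparse vectors

A unit of length at $u$ also contributes $\gamma u^2$ to the loss. The integral of this over $[-a/2,a/2]$ is the second term in the next theorem.

**Theorem 3.1.** *Fix $A<\infty$. Uniformly over $\theta\in\mathbb R^n$ with $\rho(\theta)\le(\log n)^A$,*
$$E_\theta\|\hat\theta-\theta\|_2^2\le(1+o(1))\Big(\rho(\theta)+\frac{\gamma a^3}{12}\Big).$$
*If in addition $\max_i|\theta_i|\le a-\sqrt a$, then, uniformly, with $\bar\theta=n^{-1}\sum_i\theta_i$,*
$$E_\theta\|\hat\theta-\theta\|_2^2=(1+o(1))\Big(\sum_{i=1}^n(\theta_i-\bar\theta)^2+\frac{\gamma a^3}{12}\Big).$$

*Proof.* See Section C.2. ∎

**Remark 3.2.** Consider the nearly black vectors with at most $s_n\le(\log n)^A$ nonzero coordinates, of arbitrary size. The maximal risk over this class is asymptotic to $s_na^2+\gamma a^3/12$; for the lower bound take $s_n$ coordinates equal to $a-\sqrt a$. For $s_n\to\infty$ the minimax risk is asymptotic to $s_na^2$ [4]. In this range the GMLEB estimator is thus asymptotically minimax if and only if $s_n/\sqrt{\log n}\to\infty$. We make no claim for nearly black classes with more signals than this range allows.

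### 3.2 Adaptive minimaxity

Let $\Theta_n=\{\theta:n^{-1}\sum_i|\theta_i|^p\le C_n^p\}$, and let $\mathcal R_n$ be the minimax risk over $\Theta_n$ for the loss $\|\cdot\|_2^2$.

**Theorem 3.3.** *For every $0<p<\infty$ and every sequence $C_n\to0$,*
$$\sup_{\theta\in\Theta_n}E_\theta\|\hat\theta-\theta\|_2^2=(1+o(1))\Big(\mathcal R_n+\frac{\gamma}{12}(2\log n)^{3/2}\Big).$$
*In particular, $\hat\theta$ is asymptotically minimax if and only if $\mathcal R_n/(\log n)^{3/2}\to\infty$.*

*Proof.* We use two published results, both for $C_n\to0$.

- By [8, Theorem 2] there is $\kappa=\kappa(p)$ such that the maximal risk is $(1+o(1))\mathcal R_n$ whenever $n^{1/(p\wedge2)}C_n/(\log n)^{\kappa}\to\infty$.
- By [3], $\mathcal R_n\sim nC_n^2$ if $p\ge2$ and $nC_n^2\to\infty$. If $p<2$ and $nC_n^p/(\log C_n^{-p})^{p/2}\to\infty$, then $\mathcal R_n\sim nC_n^p(2\log C_n^{-p})^{1-p/2}$.

After increasing $\kappa$ if necessary, $\mathcal R_n\gg a^3$ in the range of the first result, and the theorem holds there. By passing to subsequences we may therefore assume that $n^{1/(p\wedge2)}C_n\le(\log n)^{\kappa+1}$.

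Put $\rho^*=nC_n^pa^{2-p}$ if $p<2$, and $\rho^*=nC_n^2$ otherwise. The second result and the monotonicity of $\mathcal R_n$ in $C_n$ give $\mathcal R_n=(1+o(1))\rho^*+o(a^3)$. Since $\rho(\theta)\le\rho^*$ on $\Theta_n$, Theorem 3.1 gives the upper bound.

For the lower bound we apply the second part of that theorem. If $p<2$, take $\lfloor\rho^*/a^2\rfloor$ coordinates equal to $a-\sqrt a$ and the others zero. If $p\ge2$, take $\theta_i=(-1)^iC_n$. ∎

## Appendix A Notation

Put $e_u(x)=e^{ux-u^2/2}$. For a probability measure $G$ and a set $U$ define
$$r=\frac{f_G}{\varphi}=\int e_u\,dG,\qquad t=\frac{r'}r,\qquad H(G)^2=n\int(\sqrt r-1)^2\varphi,$$
$$v_U=\int_Ue_u\,dG,\qquad v=v_{\{|u|>1\}},\qquad z=r-1-v.$$
The function $t$ is the posterior mean under $G$ and is nondecreasing. Unless stated otherwise $G=\hat G$, so that $\hat\theta_i=t(Y_i)$. We also put
$$K(x)=n\bar\Phi(|x|),\qquad \Omega=[-a-2,a+2],\qquad \eta=a^{-1/2}.$$

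The NPMLE satisfies [17]
$$D(u):=\sum_{i=1}^n\frac{e_u(Y_i)}{r(Y_i)}\le n\quad\text{for all }u,\quad\text{with equality on the support of }\hat G.\tag{A.1}$$
As in [8], this implies
$$r(Y_i)\ge e^{(Y_i^2-a^2)/2},\qquad|t(Y_i)-Y_i|\le a.\tag{A.2}$$
For the first bound take $u=Y_i$. The second follows by Jensen's inequality, since the posterior mean of $e^{(u-y)^2/2}$ given $y$ is $e^{y^2/2}/r(y)$.

Fix $A\ge2$ and a sequence of vectors with $\rho(\theta)\le(\log n)^A$. Let $B=\{i:|\theta_i|\le1\}$ and $S=B^c$, so that $|S|\le(\log n)^A$. The average of the $\theta_i$ over $B$ is at most $n^{-1/2+o(1)}$ in absolute value. As $\hat\theta$ is translation equivariant, we subtract this average from all coordinates, keeping $B$ and $S$ unchanged. This increases $\rho=\rho(\theta)$ by at most $o(1)$. In the second part of Theorem 3.1 the new $\rho$ equals $\sum_i(\theta_i-\bar\theta)^2+o(1)$.

Now $\sum_B\theta_i=0$ and $|\theta_i|\le2$ on $B$, so Taylor expansion gives $|\sum_Be_{\theta_i}(x)-n|\lesssim(\log n)^Ae^{3|x|}$. For
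$$\mathbb Gg=\sum_{i\in B}g(Y_i)-n\int g\varphi$$
it follows that
$$|E\,\mathbb Gg|\lesssim(\log n)^A\|g\|,\qquad \sum_{i\in B}Eg(Y_i)^2\lesssim\begin{cases}n\|g\|^2&\text{if $g$ vanishes off }[-2a,2a],\\ n\|g\|^2+1&\text{if }|g|\le1.\end{cases}\tag{A.3}$$

The letter $R$ denotes a number with $1\le R^2\le(\log n)^{A+2}$. With $C_1$ as in Lemma D.1, define $x_0>0$ by $K(x_0)=C_1R^2$, and put $I=[-x_0,x_0]$. Then $0<a(a-x_0)\lesssim\log a$.

The number $\delta\in(0,1/20]$ is fixed as $n\to\infty$, and all inequalities are for large $n$. Constants in $\lesssim$ do not depend on $\delta$, but the generic constant $c>0$ may. A term is *negligible* if it is $O_P(n^{-c})$. We write $\xi=o_*(b_n)$ if $\lim_{\delta\downarrow0}\limsup_nP(|\xi|>\epsilon b_n)=0$ for all $\epsilon>0$. Statements about the positive half-line also hold for the negative one, by symmetry.

The lemmas in Appendix D do not depend on Appendices B and C.

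## Appendix B Proofs for the NPMLE

### B.1 Localisation

Put $R_n^2=C_0(\rho/a^2+a)$, for a sufficiently large constant $C_0$.

**Proposition B.1.** *We have $P(H(\hat G)>R_n)\le e^{-ca}$ and $P\big(H(\hat G)^2>(\log n)^{A+2}\big)\le n^{-3}$.*

*Proof.* Let $R\ge R_n$ and suppose that $H(\hat G)>R$. Following a standard device for convex models [21], consider $G_\lambda=(1-\lambda)\delta_0+\lambda\hat G$ for $0\le\lambda\le1/2$, with density ratio $r_\lambda\ge1/2$. The function
$$Q(\lambda)=n\int(1/r_\lambda-1)\varphi=n\int\frac{(r_\lambda-1)^2}{r_\lambda}\varphi$$
is continuous, with $Q(0)=0$, $Q(\lambda)\ge H(G_\lambda)^2$ and $Q(1/2)\ge H(\hat G)^2/2$. Hence $Q(\lambda)=R^2/2$ for some $\lambda$.

Put $h=1-1/r_\lambda$. The log likelihood is concave in $\lambda$ and maximal at 1, so its derivative is nonnegative: $\sum_ih(Y_i)\ge0$. We split this sum as in [22]. Every term is at most 1, and $h$ is negligible on $[-a/2,a/2]$ by Lemma D.1(v). So the sum over $S$ is at most $N+o(1)$, where $N=\#\{i\in S:|Y_i|>a/2\}$. The sum over $B$ equals $\mathbb Gh-R^2/2$. Thus either $N>R^2/8$ or $\mathbb Gh>R^2/4$.

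The function $h$ belongs to the class $\mathcal H$ of functions $1-1/r$ with $r\ge1/2$ and $H(G)\le R$. These satisfy $|h|\le1$ and $n\|h\|^2\lesssim R^2$. As $r$ is convex, they have total variation at most 4, and Lemma D.2(i) gives $E\sup_{\mathcal H}|\mathbb G(h1_{I^c})|\lesssim R$.

On $I$ the function $h$ is a 4-Lipschitz function of $z+v$ that vanishes at zero. Symmetrisation, the contraction principle [16, Theorem 4.12], (A.3) and Lemma D.3 give $E\sup_{\mathcal H}|\mathbb G(h1_I)|\lesssim R\sqrt a$.

For large $C_0$ both expectations together are at most $R^2/8$. Talagrand's inequality [14], for a uniformly bounded class with variance $\lesssim R^2$, now gives $P(\sup_{\mathcal H}\mathbb Gh>R^2/4)\le e^{-cR^2}$.

Finally, $N\le|S|$ always. Moreover $N\le16\rho/a^2$ unless $|\varepsilon_i|>a/4$ for some $i\in S$, which has probability at most $n^{-c}$. Both claims follow. ∎

From here on $R=R_n$ unless stated otherwise. We work on the event that $H(\hat G)\le R$ and $\max_i|\varepsilon_i|\le a$, which has probability tending to one. On this event $Y_i\in\Omega$ for all $i\in B$.

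### B.2 The central range

**Proposition B.2.** *For fixed $0<c_1<c_2<1$,*
$$n\int_{c_1a}^{c_2a}v^2\varphi=\frac\gamma2(c_2-c_1)a+o_P(a).$$

*Proof.* Put $\bar e_u(x)=e^{ux-u^2}$. Then $\bar e_u^2\varphi=\varphi(\cdot-2u)$ and $\langle\bar e_u,\bar e_{u'}\rangle=e^{-(u-u')^2/2}$. All estimates below are uniform in $u\in[\delta a,(1/2-\delta)a]$. For such $u$,
$$\sup_\Omega\bar e_u\le n^{1/2-2\delta^2+o(1)},\qquad\int\bar e_u\varphi=e^{-u^2/2}\le n^{-\delta^2}.\tag{B.1}$$

*Step 1: linearisation.* We have
$$e^{-u^2/2}(D(u)-n)=\mathbb G\bar e_u-\sum_{B}\bar e_u(1-1/r)(Y_i)+\sum_S(\bar e_u/r)(Y_i).$$
Each term of the last sum is at most $2\bar e_u(a)$. This follows from Lemma D.1(v) if $|Y_i|\le a$, and from (A.2) otherwise. By (B.1) the last sum is therefore negligible after division by $\sqrt n$.

Lemmas D.1(v) and D.2(iii), together with (B.1), show that $n^{-1/2}\mathbb G(\bar e_u(1-1/r)1_\Omega)$ is negligible. Furthermore, on $\Omega$,
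$$|1-1/r-v1_I|\lesssim|z|+\frac{n^{o(1)}}{n\varphi},$$
by Lemma D.1(ii) on $I$ and because $n\varphi\le n^{o(1)}$ off $I$. By (B.1) the integral of the right side against $\sqrt n\,\bar e_u\varphi$ over $\Omega$ is negligible.

Put $V=\sqrt n\,v1_I$, so that $\|V\|\lesssim R$. Then (A.1) gives, up to negligible terms,
$$n^{-1/2}\mathbb G\bar e_u\le\langle\bar e_u,V\rangle,\quad\text{with equality on the support of }\hat G.\tag{B.2}$$

*Step 2: Gaussian approximation.* Let $\mathbb G^0$ be the process $\mathbb G$ for the sample $\varepsilon_1,\ldots,\varepsilon_n$. Then
$$\mathbb G\bar e_u-\mathbb G^0\bar e_u=\sum_B(e^{u\theta_i}-1)\bar e_u(\varepsilon_i)-\sum_S\bar e_u(\varepsilon_i).$$
Since $\sum_B\theta_i=0$, this expression and its derivative in $u$ have second moments at most $n^{o(1)}$. So its supremum is negligible after division by $\sqrt n$.

By [15] there is, on a suitable probability space, a Brownian bridge $\beta^\circ(s)=\beta(s)-s\beta(1)$ such that
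$$\sup_x\big|\mathbb G^01_{(-\infty,x]}-\sqrt n\,\beta^\circ(\Phi(x))\big|=O_P(\log n).$$
Partial integration over $[-a,a]$ and (B.1) show that $n^{-1/2}\mathbb G^0(\bar e_u1_{[-a,a]})$ equals $\int_{-a}^a\bar e_u\,d\beta^\circ(\Phi)$ up to a negligible term.

There are no $\varepsilon_i$ outside $[-a,a]$, and $\sqrt n\int_{|x|>a}\bar e_u\varphi$ is negligible. The Gaussian integral over $|x|>a$ and its derivative in $u$ have variances at most $n^{-c}$. The term $\beta(1)\int\bar e_u\varphi$ is negligible by (B.1). We may therefore replace the left side of (B.2) by $Z(u)=\int\bar e_u\,d\beta(\Phi)$, which is the process of Section 2.1.

*Step 3: comparison with $\Gamma$.* Write $g_\mu=\int\bar e_u\,d\mu$, so that $\Gamma(J)=\sup_\mu\{2\int Z\,d\mu-\|g_\mu\|^2\}$. Let $X=[c_1a,c_2a]$. Take $\delta$ so small that both intervals $J_\pm=[(c_1\mp\delta)a/2,(c_2\pm\delta)a/2]$ are nonempty and lie in the range of $u$ above.

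Let $d\nu=\sqrt n\,e^{u^2/2}1_{J_+}\,d\hat G$, so that $g_\nu=\sqrt n\,v_{J_+}$. By Lemma D.1(iii) the mass of $\nu$ is at most $n^{o(1)}$, and hence $\|g_\nu1_{I^c}\|$ is negligible. The equality in (B.2) and $V\ge g_\nu1_I\ge 0$ give
$$\int Z\,d\nu=\langle g_\nu,V\rangle+o_P(1)\ge\|g_\nu\|^2-o_P(1).$$
Thus $\|g_\nu\|^2\le\Gamma(J_+)+o_P(1)$. By Lemma D.1(iv), $\|(V-g_\nu)1_X\|$ is negligible. Therefore $\|V1_X\|^2\le\Gamma(J_+)+o_P(1)$.

Conversely, let $\mu$ be a measure on $J_-$ with $2\int Z\,d\mu\ge\|g_\mu\|^2$. Splitting $J_-$ into unit intervals shows that $\|g_\mu\|^2\gtrsim\mu(J_-)^2/a$. Hence $\mu(J_-)\lesssim a\sup_{J_-}|Z|=O_P(a^2)$, and $\|g_\mu1_{X^c}\|$ is negligible. The inequality in (B.2) now gives
$$2\int Z\,d\mu-\|g_\mu\|^2\le2\langle g_\mu,V1_X\rangle-\|g_\mu\|^2+o_P(1)\le\|V1_X\|^2+o_P(1).$$
So $\Gamma(J_-)\le\|V1_X\|^2+o_P(1)$. The result follows from stationarity and Lemma 2.1, on letting $\delta\downarrow0$. ∎

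### B.3 The outer range

Let $w_1=v_U$ for $U=((1/2-\delta)a,(1-\delta)a]$, and $w_2=v_U$ for $U=((1-\delta)a,\infty)$.

**Proposition B.3.**

(i) *$n\int(w_1^2/r)\varphi=o_*(R^2)$.*

(ii) *If $\theta=0$, then $n\int((w_1+w_2)^2/r)\varphi=o_*(a)$.*

(iii) *$n\int\min(w_2,1)^2\varphi\lesssim\delta R^2+1$.*

*Proof.* Let $w=v_U$ be $w_1$ or $w_1+w_2$, and put $m=\hat G(U)$. Lemma D.1(iii) gives $m\le n^{-0.7}$. Integrating (A.1) over $U$ gives $\sum_i(w/r)(Y_i)=nm=n\int w\varphi$. We rearrange this as
$$\sum_B\big(w(1-1/r)1_I\big)(Y_i)+n\int_{I^c}w(1-1/r)\varphi=\mathbb G(w1_I)+\mathbb G\big((w/r)1_{I^c}\big)+\sum_S\frac wr(Y_i).\tag{B.3}$$

On the left side we use $w(1-1/r)\ge w^2/r-|z|w/r$. The terms with $|z|$ contribute $o(1)$. Indeed, on $[-2a,2a]$ they give at most $n^{-1/2+o(1)}nm$, and elsewhere we use $w/r\le1$ and Lemma D.1(i).

On $I$ we have $1/2\le r\le3$. Also $w^2 1_I$ is a difference of two monotone functions with values in $[0,1]$ and $\varphi$-integrals $\lesssim R^2/n$. So $\mathbb G(w^21_I)=O_P(R^{3/2})$ by Lemma D.2(ii). Consequently $n\int(w^2/r)\varphi$ is at most a constant times the left side of (B.3), plus $o_P(R^2)$.

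On the right side, Lemma D.3 with $L(U)\lesssim\delta a+\log a$ gives $\mathbb G(w1_I)=o_*(R^2)$. The function $w/r$ is the posterior probability of the interval $U$ given $x$. It is a difference of two monotone functions with values in $[0,1]$, so the second term is $O_P(R)$ by Lemma D.2(i). If $\theta=0$, then $S$ is empty and $R^2\asymp a$, which proves (ii).

For (i) we split the sum over $S$ at the detection boundary.

- If $|Y_i|\le a-\eta$, then $(w_1/r)(Y_i)\lesssim R/\sqrt{K(a-\eta)}\lesssim R\sqrt a\,e^{-\sqrt a/2}$.
- If $Y_i\le-a-\eta$, then $(w_1/r)(Y_i)\le w_1(0)\lesssim R/\sqrt n$, by (A.2).
- If $Y_i\ge a+\eta$, then $w_1(Y_i)\le e^{(1-\delta)a(Y_i-x_0)}$, while $r(Y_i)\ge e^{a(Y_i-a)}$ by (A.2). The ratio is at most $a^{O(1)}e^{-\delta\sqrt a}$.

As $|S|\le(\log n)^A$, these terms sum to $o(1)$. The other terms are at most 1. Their expected number is $\lesssim\eta\,\#\{i:|\theta_i|>a/2\}+|S|\bar\Phi(a/3)=o(R^2)$. This proves (i).

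For (iii), if $w_2\not\equiv0$, then $(\log w_2)'\ge\lambda:=(1-\delta)a$. Let $x_*\ge x_0$ be the point where $w_2=1$, or $a$ if there is no such point below $a$. Then $w_2(x_*-y)\le e^{-\lambda y}$ for $y\ge0$, so
$$n\int\min(w_2,1)^2\varphi\le n\varphi(x_*)\int_0^\infty e^{-(2\lambda-x_*)y}\,dy+K(x_*)\lesssim\frac{n\varphi(x_*)}a.$$
If $x_*=a$, this is at most a constant. Otherwise $w_2(x_*+y)\ge e^{\lambda y}$ for $y\ge0$, and Lemma D.1(ii) gives
$$R^2\gtrsim n\varphi(x_*)\int_0^\infty e^{-\delta ay-y^2/2}\,dy\gtrsim\frac{n\varphi(x_*)}{\delta a}.\qquad∎$$

## Appendix C Proofs of the main results

### C.1 Proof of Theorem 2.2

Here $R^2\asymp a$. With $q(r)=\log r-1+1/r\ge0$ we have
$$\Lambda_n=\sum_iq(r(Y_i))+(n-D(0)),\qquad n-D(0)\ge0.$$
We split the sum into three ranges.

*The range $\delta a<|Y_i|\le(1-\delta)a$.* Here $r\to1$ uniformly, so $q(r)=(1/2+o(1))(r-1)^2$. By Lemmas D.1(v) and D.2(iii), the sum of the $(r(Y_i)-1)^2$ equals the integral of $n(r-1)^2\varphi$ over this range, up to a negligible term. The contribution of $z$ to this integral is negligible too. By Proposition B.2 the range contributes $\gamma(1-2\delta)a/2+o_P(a)$.

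*The range $|Y_i|\le\delta a$, and the term $n-D(0)$.* Put
$$m=\hat G(|u|>\delta a),\qquad w=v_{\{|u|>\delta a\}},\qquad w_0=\int_{|u|\le\delta a}(e_u-1)\,d\hat G.$$
Then $r-1=w_0+w-m$, and $w_0=z+v_{\{1<|u|\le\delta a\}}+m$. By Lemma D.1(iii), $m\le n^{-1/2-\delta^2+o(1)}$.

From (A.1) we have $\sum_i(w_0/r)(Y_i)=(1-m)(n-D(0))$ and $\sum_i(w/r)(Y_i)=nm$. Substituting $1/r=1-(w_0+w-m)/r$ in the first identity yields
$$(1-m)^2(n-D(0))+\sum_i\frac{w_0^2}r(Y_i)=\mathbb Gw_0-\sum_i\frac{w_0w}r(Y_i).$$
As $w_0\ge-n^{-1/2+o(1)}$ on $\Omega$, the last term, with its sign, is at most $n^{-1/2+o(1)}nm=o(1)$.

Lemma D.3 gives $\mathbb G(w_01_I)=o_*(a)$. Off $I$ we have $|w_0(x)|\le n^{-c}e^{\delta a(|x|-x_0)}$, by Lemma D.1(i) and (iv). The expectations under $P_0$ and under $n\varphi$ of this envelope, summed over the sample, are negligible, and hence so is $\mathbb G(w_01_{I^c})$. Both terms on the left of the display are therefore $o_*(a)$.

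For $|x|\le\delta a$, Lemma D.1(iv) gives $w(x)\le n^{-c}/\sqrt{n\varphi(x)}$. Since
$$E\sum_i\frac{1_\Omega(Y_i)}{n\varphi(Y_i)}\lesssim a\tag{C.1}$$
and $nm^2\to0$, the sum of the $q(r(Y_i))\lesssim(w_0^2+w^2+m^2)(Y_i)$ over this range is $o_*(a)$.

*The range $Y_i>(1-\delta)a$, and its mirror image.* Now put $w=w_1+w_2$. On $[(1-\delta)a,a+2]$, Lemma D.1(i) and (iv) give $|r-1-w|\le n^{-c}/\sqrt{n\varphi}$. By (C.1) it suffices to bound the sum of the $g(Y_i)$, for the nondecreasing function $g=q(1+w)$. On this interval $g\lesssim w^2/r$.

By Lemma D.1(ii) and monotonicity, $w(x)\lesssim1+R^2/K(x)$ for $x\ge0$. Also $1/K(\max_iY_i)=O_P(1)$. So with probability tending to one, $g(Y_i)\le2\log a$ for all $i$.

Apply Lemma D.2(ii) to the function $\min\{g(x\wedge(a+2)),2\log a\}1_{x>(1-\delta)a}$, divided by $2\log a$. This bounds the sum by
$$Cn\int\frac{w^2}r\varphi+o(1)+O_P(R^{3/2}\log a),$$
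which is $o_*(a)$ by Proposition B.3(ii).

The theorem follows on letting $\delta\downarrow0$. ∎

### C.2 Proof of Theorem 3.1

Note that $a^2R^2\asymp\rho+a^3$. Put $T_n=\sum_Bt(Y_i)^2$.

*Step 1: the limit of $T_n$.* On $|x|\le(1-\delta)a$ we have $r\to1$ uniformly. By Lemma D.1(iv),
$$|v'-xv/2|\le\delta av+n^{-c}/\sqrt{n\varphi}$$
on this range. Moreover $n\|z'\|^2\lesssim R^2$ and $n\|v1_I\|^2\lesssim R^2$. It follows that
$$n\int_{|x|\le\delta a}t^2\varphi\lesssim\delta^2a^2R^2+R^2.\tag{C.2}$$
By Proposition B.2 and approximation of $x^2$ by step functions, it also follows that
$$n\int_{|x|\le(1-\delta)a}t^2\varphi=2\int_0^a\frac{x^2}4\cdot\frac\gamma2\,dx+o_*(a^2R^2)=\frac{\gamma a^3}{12}+o_*(a^2R^2).$$

On $[(1-\delta)a,a+2]$, Lemma D.1(i), (iv) and (v) give
$$t^2\lesssim a^2w_1^2/r+a^2\min(w_2,1)^2+n^{-c}/(n\varphi).$$
By Proposition B.3 this interval and its mirror image contribute $o_*(a^2R^2)$.

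Extend $t|_\Omega$ by constants outside $\Omega$. The extension is monotone and bounded by a multiple of $a$, and $K(a+2)\to0$. Lemma D.2(ii), applied to the squares of its positive and negative parts, gives
$$T_n=n\int_\Omega t^2\varphi+O_P(a^2R^{3/2})=\frac{\gamma a^3}{12}+o_P(a^2R^2).$$

*Step 2: the cross term.* By the Cauchy–Schwarz inequality,
$$\Big|\sum_B\theta_it(Y_i)\Big|\le\Big(\rho\sum_Bt(Y_i)^21_{|Y_i|\le\delta a}\Big)^{1/2}+\Big(T_n\sum_B\theta_i^21_{|Y_i|>\delta a}\Big)^{1/2}.$$
The first term is $o_*(a^2R^2)$, by (C.2) and Lemmas D.1(v) and D.2(iii). In the second term the sum has expectation at most $\rho n^{-c}$. So the cross term is $o_P(a^2R^2)$.

*Step 3: expectations.* We now leave the event fixed after Proposition B.1. Suppose that $H(\hat G)\le R'$, for $1\le R'^2\le(\log n)^{A+2}$, and that $\max_B|Y_i|\le2a$. Then $|t(Y_i)|\le3a$ on $B$ by (A.2). Lemmas D.1(v) and D.2(ii) give $T_n\lesssim(1+W)a^2R'^2$.

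By Proposition B.1 this holds with $R'=R$ except with probability $e^{-ca}$. It holds with $R'^2=(\log n)^{A+2}$ except with probability $n^{-3+o(1)}$. In all cases $T_n\le\sum_B(|Y_i|+a)^2$, which has second moment $\lesssim n^2a^4$.

Since $EW^2\lesssim1$, the Cauchy–Schwarz inequality shows that both exceptional events contribute $o(1)$ to $ET_n$. Hence $T_n/(a^2R^2)$ is uniformly integrable. So is the normalised cross term, as the cross term is at most $\rho+T_n$. Therefore
$$E\sum_B(\hat\theta_i-\theta_i)^2=\sum_B\theta_i^2+\frac{\gamma a^3}{12}+o(\rho+a^3).$$

*Step 4: the signals.* Let $i\in S$, so that $|\theta_i|\ge1/2$. By (A.2) we always have $|\hat\theta_i-\theta_i|\le a+|\varepsilon_i|$. If $|\theta_i|>a-\sqrt a/2$, this bounds the risk of the coordinate by $(1+o(1))\min(\theta_i^2,a^2)$.

Suppose instead that $|\theta_i|\le a-\sqrt a/2$. Then $|Y_i|\le a-\eta$ and $H(\hat G)\le R$, except with probability $e^{-ca}$. In that case Lemma D.1 gives
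$$|\hat\theta_i|\lesssim aR/\sqrt{K(a-\eta)}+n^{-1/2+o(1)}=o(1).$$
The exceptional event contributes $o(1)$ to the risk, so the risk of the coordinate equals $(1+o(1))\theta_i^2$.

Summing over $S$ and adding Step 3 proves both assertions. ∎

## Appendix D Technical lemmas

**Lemma D.1.** *Let $G$ be any probability measure with $H(G)\le R$, and put $\psi(y)=\min(y^2,|y|)$. The following hold uniformly in $G$.*

(i) *$z(x)=b_0+b_1x+\int_{|u|\le1}(e_u(x)-1-ux)\,dG(u)$, where $|b_0|+|b_1|+\int_{|u|\le1}u^2\,dG\lesssim R/\sqrt n$. Hence $|z|+|z'|+|z''|\lesssim Rn^{-1/2}e^{2|x|}$.*

(ii) *$n\int\psi(v)\varphi\lesssim R^2$. There is a constant $C_1\ge1$ such that $v(x)\le1$ and $v(x)\lesssim R/\sqrt{K(x)}$ whenever $K(x)\ge C_1R^2$.*

(iii) *$G(|u|>y)\le n^{-1/2+o(1)}e^{-y^2/2}$ for $1\le y\le a/2$.*

(iv) *For $-(1-\delta)a\le x\le a+2$,*
$$\int_{|u|>1,\ 2u\le x-\delta a}(1+|u|)e_u(x)\,dG(u)\le\frac{n^{-c}}{\sqrt{n\varphi(x)}}.$$
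*The same bound holds for the atoms with $2u\ge x+\delta a$, if $-a-2\le x\le(1-\delta)a$.*

(v) *On $[-2a,2a]$ the range $|u|>5a$ contributes at most $n^{-4}$ to $v$, $v'$ and $v''$, and*
$$r\ge(1+v)/2,\qquad|t|\lesssim|z'|+a\min(v,1)+n^{-4}.$$
*Moreover $n\int_{-2a}^{2a}t^2\varphi\lesssim a^2R^2$. On $\Omega$, each of $|1-1/r|$, $|t|$ and $|t'|$ is at most $n^{o(1)}(1+K)^{-1/2}$.*

*Proof.* (i) We have $\int|f_G-\varphi|\le2R/\sqrt n$. Taking Fourier transforms gives $|\int e^{i\omega u}\,dG(u)-1|\lesssim R/\sqrt n$ for $|\omega|\le1$. Integrating the real part over $\omega\in[0,1]$ bounds $\int(u^2\wedge1)\,dG$ by a multiple of $R/\sqrt n$. The imaginary part at $\omega=1$ gives the same bound for $|\int\sin u\,dG|$. Now $b_0=-G(|u|>1)$, $b_1=\int_{|u|\le1}u\,dG$, and $|u1_{|u|\le1}-\sin u|\le u^2\wedge1$.

(ii) The first claim follows from (i), since $\psi(v)\lesssim\psi(r-1)+z^2$ and $\psi(r-1)\asymp(\sqrt r-1)^2$. The function $v_+=v_{(1,\infty)}$ is nondecreasing, so $\psi(v_+(x))\,n\bar\Phi(x)\lesssim R^2$. The part $v-v_+$ is treated symmetrically. This gives the second claim.

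(iii) Since $v\le\sqrt{\psi(v)}+\psi(v)$, the Cauchy–Schwarz inequality gives
$$nG(u>y)\bar\Phi(y)\le n\int_{2y}^\infty v\varphi\lesssim R\sqrt{K(2y)}+R^2\le n^{1/2+o(1)}e^{-y^2}.$$

(iv) Put $x'=x-\delta a/2$. Then
$$\sqrt{\varphi(x)}\,e_u(x)=\sqrt{\varphi(x')}\,e_u(x')\exp\Big\{\frac{\delta a}2\Big(u-\frac x2+\frac{\delta a}8\Big)\Big\}.$$
For $2u\le x-\delta a$, the last factor multiplied by $1+|u|$ is at most $n^{-c}$. By (ii), $\sqrt{n\varphi(x')}\,v(x')\le n^{o(1)}$.

(v) For $|u|>5a$ and $|x|\le2a$ we have $u^2e_u(x)\le n^{-4}$. Hence $|v'|\le5av+n^{-4}$ and $|v''|\le25a^2v+n^{-4}$. The remaining claims follow from (i), (ii) and $t'=r''/r-t^2$. ∎

**Lemma D.2.** *There are random variables $W$ and $W'$, with $EW^2\lesssim1$ and $EW'^2\lesssim\log n$, such that the following hold.*

(i) *$E\sup_{x\ge y}(\mathbb G1_{(x,\infty)})^2\lesssim1+n\bar\Phi(y)$ for every $y$.*

(ii) *$|\mathbb Gg|\le W(1+n\int g\varphi)^{3/4}$ for all monotone $g:\mathbb R\to[0,1]$.*

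(iii) *$|\mathbb G(g1_J)|\lesssim aW'\sup_J\{(|g|+|g'|)\sqrt{1+K}\}$ for all intervals $J\subset\Omega$ and all continuously differentiable $g$.*

*Proof.* After centring and symmetrisation, and given the observations, the process in (i) is a simple random walk with $\#\{i\in B:Y_i>y\}$ steps. Doob's inequality and (A.3) give (i).

Let $W$ be the supremum of $|\mathbb G1_F|/(1+n\int_F\varphi)^{3/4}$ over all half-lines $F$. Define $W'$ in the same way with exponent $1/2$. Summing (i) over the $O(\log n)$ dyadic ranges of $1+n\int_F\varphi$ gives the moment bounds.

A monotone $g$ with values in $[0,1]$ is a mixture of indicators of half-lines, so (ii) follows from Jensen's inequality. Partial integration on each side of the origin gives (iii). ∎

The last lemma is where positivity of the mixing distribution reduces the dimension to order $a$.

**Lemma D.3.** *Let $\mathbb L$ be $\mathbb G$ or the Rademacher process of $(Y_i)_{i\in B}$. For an interval $U\subset(1,\infty)$ put*
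$$L(U)=\int_{U\cap(1,5a]}\frac{du}{1+(2u-x_0)_+}.$$
*Then, with suprema over all $G$ with $H(G)\le R$,*
$$E\sup|\mathbb L(v_U1_I)|\lesssim R\sqrt{1+L(U)},\qquad E\sup|\mathbb L(z1_I)|\lesssim R.$$

*Proof.* By (A.3), $E(\mathbb Lg)^2\lesssim n\|g\|^2$ for $g$ supported on $I$. By Lemma D.1(v) we may assume that $U\subset(1,5a]$.

Put $\tilde e_u=e_u1_I/\|e_u1_I\|$. Then $\|\partial_u\tilde e_u\|^2$ is the variance of an $N(2u,1)$ variable conditioned to lie in $I$, and so is at most 1. If $2u>x_0$, the distance of this variable to $x_0$ is stochastically smaller than an exponential variable with rate $2u-x_0$. The variance is then also at most $2/(2u-x_0)^2$.

We can therefore split $U$ into $O(1+L(U))$ intervals $U_j$ on which the curve $u\mapsto\tilde e_u$ has length at most 1. On each of them $\langle\tilde e_u,\tilde e_{u'}\rangle\ge1/2$. Integration of $\mathbb L\partial_u\tilde e_u$ and Minkowski's inequality show that $M_j=\sup_{U_j}|\mathbb L\tilde e_u|$ satisfies $EM_j^2\lesssim n$.

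Write $v_U1_I=\int_U\tilde e_u\,d\mu$. Both $\mu$ and the functions $\tilde e_u$ are nonnegative, so Lemma D.1(ii) gives
$$\sum_j\mu(U_j)^2\le2\|v_U1_I\|^2\lesssim R^2/n.$$
Hence $|\mathbb L(v_U1_I)|\le\sum_j\mu(U_j)M_j\lesssim R(\sum_jM_j^2/n)^{1/2}$. This gives the first bound.

For $|u|\le1$, the functions $\chi_u=(e_u-1-ux)/u^2$ and their derivatives in $u$ are bounded in $L^2(\varphi)$. So $E\sup_{|u|\le1}|\mathbb L(\chi_u1_I)|\lesssim\sqrt n$, and the second bound follows from Lemma D.1(i). ∎
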